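\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,xcolor}
\usepackage[margin=1.25in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=red]{hyperref}

\newcommand{\q}{\mathfrak{q}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\SDT}{\mathrm{SDT}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Aff}{\mathbf{A}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\definecolor{darkred}{rgb}{0.7,0,0}
\newcommand{\defn}[1]{{\color{darkred}\emph{#1}}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
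\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Log-supermodularity for $\q(n)$ and minuscule varieties]{Log-supermodularity for the queer Lie superalgebra\\ and for minuscule Schubert calculus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is shown that the tensor product of two crystals of irreducible polynomial representations of the queer Lie superalgebra embeds in the tensor product of the crystals indexed by the intersection and the union of their shapes. More generally, the cell transfer and sorting conjectures of Lam and Pylyavskyy on Schur $Q$-positivity are proved. The same inequality is then established in the equivariant $K$-theory of every minuscule flag variety. For the ordinary $K$-theory of Grassmannians, this is the product-differences conjecture of Thomas and Yong.
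\end{abstract}

\maketitle

\section{Introduction}

Crystal bases~\cite{K91} reduce the decomposition of a tensor product to counting. Comparing two different tensor products is harder. For $\gl(n)$, Lam, Postnikov, and Pylyavskyy~\cite{LPP} proved that
\begin{equation}\label{eq:LPP}
s_{\lambda\wedge\mu}\,s_{\lambda\vee\mu}-s_\lambda s_\mu
\end{equation}
is Schur positive, where $\wedge$ and $\vee$ denote the intersection and union of diagrams. From the skew form of this statement they deduced conjectures of Okounkov and of Fomin, Fulton, Li, and Poon. Their proof uses Temperley--Lieb immanants~\cite{RS} and a theorem of Haiman~\cite{Haiman}. There is now a proof by crystals~\cite{NP}, and a stronger inequality is due to Speyer~\cite{Speyer}.

The irreducible polynomial representations of the queer Lie superalgebra $\q(n)$ also have crystals $\SDT(\lambda)$, and their characters are the Schur $P$-functions~\cite{GJKKK14,GJKKK15}. Salisbury and Scrimshaw~\cite{SS} embedded these crystals in one another to form a direct limit, and $K$-theoretic relatives of such constructions appear in~\cite{MS,MT}. Embeddings between their tensor products have remained conjectural. Lam and Pylyavskyy~\cite{LP08} conjectured that, for shifted skew shapes,
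\begin{equation}\label{eq:LP}
Q_{(\lambda\wedge\mu)/(\rho\wedge\sigma)}\,Q_{(\lambda\vee\mu)/(\rho\vee\sigma)}-Q_{\lambda/\rho}\,Q_{\mu/\sigma}
\end{equation}
is Schur $Q$-positive. It was known to be monomial positive~\cite{LP07,LP08}. Thomas and Yong~\cite{TY} conjectured that~\eqref{eq:LPP} remains positive, up to the usual alternating signs, in the $K$-theory of a Grassmannian. They raised the same question for all minuscule varieties, where it was open even in cohomology.

We prove both conjectures. The positivity of~\eqref{eq:LP} follows from a criterion for linear combinations of products of two skew $Q$-functions, and it yields the embedding of $\q(n)$-crystals. (See Theorem~\ref{thm:criterion} and Corollaries~\ref{cor:transfer} and~\ref{cor:crystal}.) The conjecture of Thomas and Yong is proved for all minuscule varieties at once, and in torus-equivariant $K$-theory. (See Theorem~\ref{thm:K}.) We do not address the question of~\cite{SS} whether their limit is a crystal basis of the upper half of the quantum group.

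Our method is to degenerate a product of two Schubert varieties inside the affine Grassmannian. By work of Baumann, Kamnitzer, and Knutson~\cite{BKK}, the components of the limit are recorded by a basis lifting the crystal $B(\infty)$ of the dual group. The relevant root strings have at most three elements, and this forces every component of the limit for $(\lambda,\mu)$ to occur in the limit for $(\lambda\wedge\mu,\lambda\vee\mu)$. (See Theorem~\ref{thm:cycles}.) In $K$-theory, we realize each structure constant as the dimension of a top cohomology group on the limit, where an inclusion of schemes gives a surjection. This step adapts the positivity arguments of Brion~\cite{Br02} and of Anderson, Griffeth, and Miller~\cite{AGM} to a degenerate fiber.

Not every inequality for $\gl(n)$ has a queer analog. It is shown in~\cite{LPP} that $s_{(\lambda+\mu)/2}^2-s_\lambda s_\mu$ is Schur positive when $\lambda+\mu$ has even parts. However, there is a ring homomorphism
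\[
Q_\lambda\longmapsto \prod_i\frac1{\lambda_i!}\prod_{i<j}\frac{\lambda_i-\lambda_j}{\lambda_i+\lambda_j}>0
\]
(see~\cite[III.8]{Mac}), and for $\lambda=(n,\dots,2,1)$ and $\mu=(n+2,\dots,4,3)$ it gives
\[
\frac{Q_\lambda Q_\mu}{Q_{(\lambda+\mu)/2}^2}\longmapsto\frac{(n+3)^2(n+4)}{12(n+1)(2n+3)}.
\]
This exceeds $1$ for $n=16$, so the midpoint inequality fails for Schur $Q$-functions.

\section{Background}

All varieties are complex. We identify a strict partition both with its shifted diagram and with the set of its nonzero parts. The symbols $\wedge$ and $\vee$ always refer to diagrams.

\subsection{Schur $Q$-functions and $\q(n)$-crystals}

Let $\Gamma$ be the real span of the Schur $Q$-functions~\cite[III.8]{Mac}. Put $P_{\lambda/\rho}=2^{\ell(\rho)-\ell(\lambda)}Q_{\lambda/\rho}$, which is zero unless the diagram of $\lambda$ contains that of $\rho$. The form $\langle P_\lambda,Q_\mu\rangle=\delta_{\lambda\mu}$ makes the product adjoint to the coproduct $f\mapsto f(x,y)$, and $\langle P_{\lambda/\rho},f\rangle=\langle P_\lambda,fQ_\rho\rangle$. An element of $\Gamma$ is \defn{Schur $Q$-positive} if it is a nonnegative combination of the $Q_\nu$.

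For $\ell(\lambda)\le n$, let $\SDT(\lambda)$ be the $\q(n)$-crystal of semistandard decomposition tableaux of shape $\lambda$. By~\cite{GJKKK14}, the crystal $\SDT(\lambda)\otimes\SDT(\mu)$ is a disjoint union of crystals $\SDT(\nu)$ with $\ell(\nu)\le n$. The multiplicity of $\SDT(\nu)$ is the coefficient of $P_\nu$ in $P_\lambda P_\mu$.

\subsection{Cominuscule varieties}

Let $G$ be a simple adjoint group with opposite Borel subgroups $B_\pm=TN_\pm$, simple roots $\beta_i$, and simple coroots $\alpha_i$, for $i\in I$. Let $\Gr=G(\!(z)\!)/G[\![z]\!]$ be the affine Grassmannian. Fix a dominant minuscule coweight $\varpi$. The orbit $X=Gz^\varpi\subset\Gr$ is a \defn{cominuscule} flag variety. It is \defn{minuscule} when $G$ is simply laced, and every minuscule variety has such a presentation.

We recall the standard combinatorics of $X$ (see~\cite{Green,Proctor}). There is a finite poset, with elements colored by $I$, whose order ideals $\lambda$ index the $T$-fixed points $z^{\wt(\lambda)}$ of $X$. Write $\wedge$ and $\vee$ for intersection and union of ideals. Adding an element of color $i$ adds $\alpha_i$ to the weight. The pairing $\langle\beta_i,\wt(\lambda)\rangle$ is $1$ if $\lambda$ has a removable element of color $i$, is $-1$ if it has an addable one, and is $0$ otherwise. Such an element is unique.

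Set $X_\lambda=\overline{B_+z^{\wt(\lambda)}}$ and $X^\lambda=\overline{B_-z^{\wt(\lambda)}}$, of dimension and codimension $|\lambda|$, respectively. For $\rho\subseteq\lambda$, the variety $X_\lambda^\rho=X_\lambda\cap X^\rho$ is irreducible of dimension $|\lambda|-|\rho|$. Translation by the longest Weyl group element exchanges the two families of Schubert varieties and reverses the order on ideals.

Let $U^+$ be the algebra generated by the Chevalley generators $E_i$ of the Langlands dual Lie algebra. The representation $V$ of highest weight $\varpi$ has a basis $\{v_\lambda\}$ on which $E_i$ adds an element of color $i$, or acts by zero if there is none to add.

\begin{ex}\label{ex:LG}
Let $G=\mathrm{PSp}_{2r}$ and $I=\{0,\dots,r-1\}$. Then $X$ is the Lagrangian Grassmannian of $\CC^{2r}$, the ideals are the strict partitions with parts at most $r$, and $V$ is the spin representation. The operator $E_0$ creates a part $1$, and $E_i$ for $i>0$ changes a part $i$ to $i+1$. By~\cite{Pragacz}, there is a ring homomorphism $\Gamma\to H^*(X)$ sending $Q_{(j)}$ to the $j$-th Chern class of the dual tautological bundle. It sends $Q_\nu$ to $[X^\nu]$ if $\nu_1\le r$, and to zero otherwise.
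\end{ex}

\subsection{The Mirkovi\'c--Vilonen basis}

Let $A$ be the graded dual of $U^+$, with product dual to the coproduct of $U^+$. Define operators on $A$ by
\[
(e_i\phi)(x)=\phi(xE_i),\qquad (e_i^*\phi)(x)=\phi(E_ix).
\]

\begin{dfn}[{see~\cite{BKK,BK}}]
A homogeneous basis $\BB$ of $A$ containing $1$ is \defn{biperfect} if the following holds for each $e\in\{e_i,e_i^*:i\in I\}$ and each $a\ge0$: the operator $e^a/a!$ maps $\{b\in\BB: e^ab\ne0,\ e^{a+1}b=0\}$ injectively into $\BB$.
\end{dfn}

In this case the kernel of each $e^a$ is spanned by a subset of $\BB$.

Put $S_\pm^\eta=N_\pm(\!(z)\!)z^\eta$. An \defn{MV cycle} of type $(\eta,\theta)$ is an irreducible component of $\overline{S_+^\eta\cap S_-^\theta}$. Its dimension is the height of $\eta-\theta$~\cite{MV}.

The Beilinson--Drinfeld Grassmannian for the points $0$ and $t$ is a family over $\Aff^1$ with fiber $\Gr\times\Gr$ for $t\ne0$ and fiber $\Gr$ for $t=0$. For subvarieties $Z,Z'\subset\Gr$, the \defn{fusion} $Z*Z'$ is the cycle of the scheme-theoretic fiber at $t=0$ of the closure of $Z\times Z'\times(\Aff^1\setminus0)$.

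\begin{thm}[{\cite[Sections~5--7]{BKK}}]\label{thm:BKK}
There is a biperfect basis $\BB$ of $A$ and, for all $(\eta,\theta)$, a bijection $Z\mapsto b_Z$ from the MV cycles of type $(\eta,\theta)$ to the elements of $\BB$ of degree $\eta-\theta$, with the following properties.
\begin{enumerate}
\item\label{BKK:e} If $Z$ has type $(\eta,\theta)$, then $e_ib_Z$ is a combination, with strictly positive coefficients, of the $b_{Z'}$ for the MV cycles $Z'\subset Z$ of type $(\eta,\theta+\alpha_i)$.
\item\label{BKK:product} If $Z$ and $Z'$ are MV cycles, then $Z*Z'=\sum m_{Z''}Z''$ is a sum of MV cycles whose type is the sum of the two types, and $b_Zb_{Z'}=\sum m_{Z''}b_{Z''}$.
\end{enumerate}
\end{thm}

In~\cite{BKK}, the cycles are translated by $z^{-\eta}$ so that $\eta=0$.

Let $\cX$ be the closure of $X\times X\times(\Aff^1\setminus0)$, and put $R_t=\CC[z]/(z(z-t))$. The $G[z]$-orbit of the section $(z(z-t))^\varpi$ is an open subvariety $\cD\subset\cX$, smooth over $\Aff^1$ (see~\cite[Section~3.1]{Zhu}). Since $\varpi$ is minuscule, its fibers are $\cD_t=X(R_t)$. Thus $\cD_t=X\times X$ for $t\neq0$, and $\cD_0$ is the tangent bundle of $X$.

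\subsection{Singularities and $K$-theory}

A normal variety acted on by a connected reductive group is \defn{spherical} if a Borel subgroup $B$ has a dense orbit. A minimal parabolic subgroup $B'\supset B$ \defn{raises} a $B$-orbit closure $Z$ to $B'Z$ if $B'Z\ne Z$. The closure $Z$ is \defn{multiplicity-free} if, in every sequence of raisings starting from $Z$, all of the maps $B'\times^BZ'\to B'Z'$ are birational.

\begin{thm}\label{thm:spherical}
\leavevmode
\begin{enumerate}
\item\label{sph:AP} \textup{(\cite{AP,Lit})} The $G$-variety $X\times X$ is spherical. If $G$ is simply laced, then all of its Borel orbit closures are multiplicity-free.
\item\label{sph:Brion} \textup{(\cite[Theorem~5]{Br01})} For a group with no factor of type $G_2$, $F_4$, or $E_8$, a multiplicity-free Borel orbit closure in a spherical variety has rational singularities.
\end{enumerate}
\end{thm}

Let $\partial X_\nu$ be the complement of the open cell in $X_\nu$. We will use three standard facts (see~\cite{AGM,Br05}).
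\begin{enumerate}
\item[(S1)] The classes $[\cO_{X^\nu}]$ and $[\cO_{X_\nu}(-\partial X_\nu)]$ form dual bases of $K_T(X)$ for the Euler characteristic pairing.
\item[(S2)] The variety $X_\nu$ has rational singularities. For a Bott--Samelson resolution $f$, the reduced preimage $\widetilde\partial$ of $\partial X_\nu$ has simple normal crossings and $f_*\omega(\widetilde\partial)=\omega_{X_\nu}(\partial X_\nu)$.
\item[(S3)] If $X$ is minuscule, then by the Chevalley formula the reduced divisor $\partial X_\nu$ is a hyperplane section of $X_\nu$.
\end{enumerate}

Let $y_i=e^{-\beta_i}-1$, where $e^\beta$ is the class of the $T$-module of weight $\beta$. By~\cite{AGM}, there are nonnegative integers $k_{\lambda,\mu}^{\nu,J}$, for $J\in\ZZ_{\ge0}^I$, such that
\begin{equation}\label{eq:constants}
[\cO_{X^\lambda}][\cO_{X^\mu}]=\sum_{\nu,J}(-1)^{|\nu|-|\lambda|-|\mu|}\,k_{\lambda,\mu}^{\nu,J}\;y^J\,[\cO_{X^\nu}].
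\end{equation}
Those with $J=0$ give the structure constants of $K(X)$. Those with $|\nu|+|J|=|\lambda|+|\mu|$ are the coefficients of the structure constants of $H_T^*(X)$ as polynomials in the simple roots.

\section{Main results}

We first compare fusions of Schubert varieties in any cominuscule variety. We then specialize to the Lagrangian Grassmannian to obtain the results on $Q$-functions and crystals. The last subsection treats $K$-theory.

\subsection{Fusion of two Schubert varieties}

Define $\Delta_{\lambda/\rho}\in A$ by $\Delta_{\lambda/\rho}(x)=\langle v_\lambda^*,xv_\rho\rangle$, and put $\Delta_\lambda=\Delta_{\lambda/\emptyset}$. Then
\[
(\Delta_{\lambda/\rho}\Delta_{\mu/\sigma})(x)=\langle v_\lambda^*\otimes v_\mu^*,\,x(v_\rho\otimes v_\sigma)\rangle.
\]

\begin{lemma}\label{lem:richardson}
For $\rho\subseteq\lambda$, the variety $Z=X_\lambda^\rho$ is an MV cycle of type $(\wt(\lambda),\wt(\rho))$, and $b_Z=\Delta_{\lambda/\rho}$.
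\end{lemma}

\begin{proof}
A dense subset of $Z$ lies in $S_+^{\wt(\lambda)}\cap S_-^{\wt(\rho)}$, and $Z$ has the required dimension. This proves the first claim.

For the second, we use induction on $|\lambda|-|\rho|$. Both sides equal $1$ when $\rho=\lambda$. The complement of $S_-^{\wt(\rho)}$ in $Z$ is the union of the $X_\lambda^{\rho'}$, where $\rho'\subseteq\lambda$ is obtained by adding one element to $\rho$. By Theorem~\ref{thm:BKK}(\ref{BKK:e}) and induction, $e_ib_Z$ is a positive multiple of the basis element $\Delta_{\lambda/\rho'}$ if there is such an element of color $i$, and is zero otherwise. In particular $e_i^2b_Z=0$, so the multiple is $1$ by biperfectness. Hence $e_ib_Z=e_i\Delta_{\lambda/\rho}$ for all $i$. An element of nonzero degree is determined by its images under the $e_i$.
\end{proof}

Let $L=U^+(v_\emptyset\otimes v_\emptyset)$, a simple submodule of $V\otimes V$. The surjection $U^+\to L$ identifies $L^*$ with the span of the products $\Delta_\lambda\Delta_\mu$ in $A$. On this subspace, $e_i^*$ is the transpose of $E_i$. A \defn{monomial} is a product of generators $E_i$.

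\begin{lemma}\label{lem:strings}
The space $L^*$ is spanned by $\BB\cap L^*$. Let $b\in\BB$ and $\phi$ lie in the dual $L_\theta^*$ of a weight space, and write $[b]\phi$ for the coefficient of $b$ in $\phi$.
\begin{enumerate}
\item\label{str:step} Suppose $e_i^*b\ne0$. Then $m=\langle\beta_i,\theta\rangle$ lies in $\{0,1,2\}$. With $a=\max(m,1)$ and $e=(e_i^*)^a/a!$, we have $eb\in\BB$ and $[b]\phi=[eb](e\phi)$.
\item\label{str:positive} If $\phi(M)\ge0$ for every monomial $M$, then $[b]\phi\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The kernel of $U^+\to L$ is $\sum_iU^+E_i^{n_i+1}$, where $n_i=-2\langle\beta_i,\wt(\emptyset)\rangle$. Thus $L^*=\bigcap_i\ker e_i^{n_i+1}$, which is spanned by a subset of $\BB$.

Every weight of $V\otimes V$ pairs with $\beta_i$ to give an integer between $-2$ and $2$. Hence $e_i^*$ kills $L_\theta^*$ if $m<0$, and $(e_i^*)^{a+1}$ kills it if $m\ge0$. If $m=2$, then $(e_i^*)^2$ is injective on $L_\theta^*$ by $\mathfrak{sl}_2$-theory. In all cases $eb\neq0$. By biperfectness, $e$ sends the basis elements of $L_\theta^*$ that it does not kill to distinct basis elements. This proves~(\ref{str:step}).

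Each $b\ne1$ has $e_i^*b\ne0$ for some $i$, and the hypothesis of~(\ref{str:positive}) passes from $\phi$ to $e\phi$. So~(\ref{str:positive}) follows by induction from the case $[1]\phi=\phi(1)$.
\end{proof}

The lemma says that the basis of $L$ dual to $\BB\cap L^*$ is given by monomials in divided powers. For canonical bases of level two in type $A$, this phenomenon is known from~\cite{LM}.

\begin{thm}\label{thm:cycles}
Every component of $X_\lambda*X_\mu$ has multiplicity one and is a component of $X_{\lambda\wedge\mu}*X_{\lambda\vee\mu}$. The same holds for $X^\lambda*X^\mu$ and $X^{\lambda\wedge\mu}*X^{\lambda\vee\mu}$.
\end{thm}

\begin{proof}
Fusion is $G$-equivariant, so the second statement follows from the first. The two pairs of ideals have the same total weight $\theta$. By Theorem~\ref{thm:BKK}(\ref{BKK:product}) and Lemma~\ref{lem:richardson}, it suffices to show that
\[
[b](\Delta_\lambda\Delta_\mu)\ne0\quad\Longrightarrow\quad[b](\Delta_\lambda\Delta_\mu)=[b](\Delta_{\lambda\wedge\mu}\Delta_{\lambda\vee\mu})=1.
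\]
This is clear for $b=1$. Otherwise, choose $i$ with $e_i^*b\ne0$, and let $m$, $a$, $e$ be as in Lemma~\ref{lem:strings}.

In any pair of ideals of total weight $\theta$, both have a removable element of color $i$ if $m=2$, and at most one does if $m<2$. So there is at most one pair obtained from it by removing $a$ elements of color $i$. The operator $e$ sends the product of the two $\Delta$'s to the product for this new pair, or to zero if there is no such pair. By Lemma~\ref{lem:strings}(\ref{str:step}), $e(\Delta_\lambda\Delta_\mu)$ is nonzero, say equal to $\Delta_{\lambda'}\Delta_{\mu'}$.

Removing an element from one of two ideals removes it from exactly one of their intersection and their union, and leaves the other unchanged. Applying this $a$ times gives
\[
e(\Delta_{\lambda\wedge\mu}\Delta_{\lambda\vee\mu})=\Delta_{\lambda'\wedge\mu'}\Delta_{\lambda'\vee\mu'}.
\]
The claim follows from Lemma~\ref{lem:strings}(\ref{str:step}) by induction on $|\lambda|+|\mu|$.
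\end{proof}

\subsection{Schur $Q$-positivity}

Fix finite multisets $\mathbf a$ and $\mathbf b$ of positive integers, with all multiplicities at most two. Let $a_1<\dots<a_p$ and $b_1<\dots<b_q$ be their elements of multiplicity one.

\begin{dfn}
A \defn{splitting} is a quadruple $(\lambda,\mu,\rho,\sigma)$ of strict partitions such that the parts of $\lambda$ and $\mu$ together form $\mathbf a$, and those of $\rho$ and $\sigma$ together form $\mathbf b$. We identify it with the word $w\in\{+,-\}^{p+q}$ obtained by reading
\[
a_1,\dots,a_p,\ b_q,\dots,b_1
\]
and writing $+$ exactly for those $a_j$ that are parts of $\lambda$ and those $b_j$ that are parts of $\sigma$.

A \defn{cup diagram} on a finite ordered set is a noncrossing partial matching in which no unmatched point lies between the ends of an arc. A word $w$ is \defn{compatible} with a cup diagram $D$, written $w\sim D$, if every arc joins opposite signs.
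\end{dfn}

\begin{thm}\label{thm:criterion}
Let $c$ be a real function on splittings such that $\sum_{w\sim D}c(w)\ge0$ for every cup diagram $D$ on $p+q$ points. Then
\[
\sum_{w=(\lambda,\mu,\rho,\sigma)}c(w)\,Q_{\lambda/\rho}\,Q_{\mu/\sigma}
\]
is Schur $Q$-positive.
\end{thm}

For the proof, choose $k\geq2$ at least as large as all elements of $\mathbf a$ and $\mathbf b$, and work in the setting of Example~\ref{ex:LG} with $r=k+q$. A basis vector $v_\lambda\otimes v_\mu$ is determined by the multiplicities $\mathbf m\in\{0,1,2\}^r$ of the parts, together with a sign at each position of multiplicity one. The sign is $+$ for the parts of $\lambda$. For a cup diagram $D$ on these positions, let $v(\mathbf m,D)$ be the sum of the basis vectors with multiplicities $\mathbf m$ and signs compatible with $D$. The next lemma is a version of the diagram calculus of~\cite{LP08,RS}.

\begin{lemma}\label{lem:cups}
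For each $i$, the vector $E_iv(\mathbf m,D)$ is a nonnegative multiple of some $v(\mathbf m',D')$.
\end{lemma}

\begin{proof}
For $i>0$, the result is zero except for the following values of $(m_i,m_{i+1})$.
\begin{itemize}
\item For $(1,0)$ or $(2,1)$, the two entries are exchanged and the diagram is unchanged.
\item For $(2,0)$, the entries become $(1,1)$ and are joined by a new arc.
\item For $(1,1)$, the entries become $(0,2)$, and only terms with opposite signs at these positions survive. If the two points are joined, or are both unmatched, they disappear and contribute a factor $2$. If they lie on different arcs, their partners become joined. If exactly one is matched, its partner becomes unmatched.
\end{itemize}
For $i=0$, an entry $m_1=0$ becomes an unmatched point. An entry $m_1=1$ becomes $2$; this contributes a factor $2$ if the point was unmatched, and otherwise leaves its partner unmatched. If $m_1=2$, the result is zero. None of these operations creates a crossing or an unmatched point inside an arc.
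\end{proof}

For a division $(\rho,\sigma)$ of $\mathbf b$ into two strict partitions, let
\[
C=\{k+q+1-j: b_j\text{ is a part of }\sigma\},\qquad C'=\{k+1,\dots,k+q\}\setminus C.
\]
Write $\lambda\sqcup C$ for the partition obtained by adjoining the elements of $C$ to $\lambda$ as new parts.

\begin{lemma}\label{lem:rainbow}
There is a positive multiple $M_0$ of a monomial such that
\[
M_0(v_\emptyset\otimes v_\emptyset)=\sum_{(\rho,\sigma)}v_{\rho\sqcup C}\otimes v_{\sigma\sqcup C'}.
\]
\end{lemma}

\begin{proof}
The right side is a vector $v(\mathbf m,D)$, where $D$ consists of the nested arcs joining $b_j$ to $k+q+1-j$. By the preceding proof, monomials perform the following moves up to positive scalars: changing $m_1=0$ to $2$; exchanging entries $m_i>m_{i+1}$ without changing the diagram; and replacing $(2,0)$ by $(1,1)$ joined by an arc.

Suppose $\mathbf b$ has $s$ elements of multiplicity two, so $s+q\le k$. The first two moves produce $s+q$ entries $2$ followed by zeros. For $j=1,\dots,q$ in turn, apply the third move to the rightmost $2$, and carry the ends of the new arc to positions $s+j$ and $k+q+1-j$. The first $k$ entries are now weakly decreasing, so exchanges bring them into the required order.
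\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Consider the homogeneous elements
\[
\phi=\sum_wc(w)\,\Delta_{\lambda/\rho}\Delta_{\mu/\sigma}\in A,\qquad
\widetilde\phi=\sum_wc(w)\,\Delta_{\lambda\sqcup C}\,\Delta_{\mu\sqcup C'}\in L^*.
\]
The signs of $v_{\lambda\sqcup C}\otimes v_{\mu\sqcup C'}$ spell the word $w$. By Lemma~\ref{lem:cups}, the value of $\widetilde\phi$ on a monomial is therefore a nonnegative multiple of some sum $\sum_{w\sim D}c(w)$. Lemma~\ref{lem:strings}(\ref{str:positive}) shows that $\widetilde\phi$ is a nonnegative combination of $\BB$.

We claim that $\phi(x)=\widetilde\phi(xM_0)$. Both sides have the same degree, and it involves only $\alpha_0,\dots,\alpha_{k-1}$. So we may take $x$ to be a monomial in $E_0,\dots,E_{k-1}$. Such a monomial does not interact with parts larger than $k$. Since $C$ determines $(\rho,\sigma)$, the claim follows from Lemma~\ref{lem:rainbow}.

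Thus $\phi$ is obtained from $\widetilde\phi$ by applying operators $e_i$ and a positive scalar. It is a nonnegative combination of $\BB$ by Theorem~\ref{thm:BKK}(\ref{BKK:e}). By Theorem~\ref{thm:BKK}(\ref{BKK:product}) and Lemma~\ref{lem:richardson}, this says that the cycle
\[
Z=\sum_wc(w)\,X_\lambda^\rho*X_\mu^\sigma
\]
on $\cX_0$ has nonnegative coefficients. Here we use that all of its components have the same type, and terms involving an empty variety are omitted.

Lift $\varpi$ to the group of symplectic similitudes. Then a point of $\cX_t$ is a lattice between $z(z-t)\CC[z]^{2r}$ and $\CC[z]^{2r}$, and so gives a subspace of $R_t^{2r}$. Equip $R_t^{2r}$ with the coefficient of $z$ in its $R_t$-valued symplectic form. This is a nondegenerate form for every $t$. For $t\ne0$, it makes $R_t^{2r}$ the orthogonal sum of two copies of $\CC^{2r}$ with their forms scaled by $\pm1/t$, and a point of $X\times X$ gives the direct sum of its two subspaces. By continuity, every point of $\cX$ gives a Lagrangian subspace.

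The Chern classes of the dual of this bundle of subspaces define a homomorphism $\Gamma\to H^*(\cX)$. By Example~\ref{ex:LG}, the restriction of $Q_\nu$ to $\cX_0$ is zero or is pulled back from a Schubert class of the Lagrangian Grassmannian of $R_0^{2r}$. Kleiman transversality gives $\int_ZQ_\nu\ge0$. On a fiber $X\times X$, the Whitney formula shows that $Q_\nu$ restricts to the image of its coproduct. Moreover, $\int_{X_\lambda^\rho}f=\langle P_\lambda,fQ_\rho\rangle=\langle P_{\lambda/\rho},f\rangle$ for $f\in\Gamma$. Since degrees are constant in flat projective families,
\[
0\le\int_ZQ_\nu=\sum_wc(w)\int_{X_\lambda^\rho\times X_\mu^\sigma}Q_\nu
=\Bigl\langle\sum_wc(w)P_{\lambda/\rho}P_{\mu/\sigma},\,Q_\nu\Bigr\rangle.
\]
Finally, the power of $2$ relating $P_{\lambda/\rho}P_{\mu/\sigma}$ to $Q_{\lambda/\rho}Q_{\mu/\sigma}$ is the same for all splittings.
\end{proof}

The two parts of the next corollary are the cell transfer and sorting conjectures of~\cite{LP08}.

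\begin{cor}\label{cor:transfer}
\leavevmode
\begin{enumerate}
\item For all shifted skew shapes $\lambda/\rho$ and $\mu/\sigma$, the difference~\eqref{eq:LP} is Schur $Q$-positive.
\item Let $\kappa_1\ge\kappa_2\ge\cdots$ be the parts of two strict partitions $\lambda$ and $\mu$ taken together. Then $Q_{(\kappa_1,\kappa_3,\dots)}Q_{(\kappa_2,\kappa_4,\dots)}-Q_\lambda Q_\mu$ is Schur $Q$-positive.
\end{enumerate}
\end{cor}

\begin{proof}
For~(1), set
\[
h(x)=\#\{i:\lambda_i\ge x\}-\#\{i:\mu_i\ge x\},\qquad
g(x)=\#\{i:\rho_i\ge x\}-\#\{i:\sigma_i\ge x\}.
\]
The word $w$ of $(\lambda,\mu,\rho,\sigma)$ records the nonzero steps of the sequence
\[
h(1),\ h(2),\ \dots,\ h(k+1)=0=g(k+1),\ \dots,\ g(2),\ g(1),
\]
with $+$ for a step down. Passing to unions and intersections replaces each pair of counts by their maximum and minimum. Hence $w'=(\lambda\vee\mu,\lambda\wedge\mu,\rho\vee\sigma,\rho\wedge\sigma)$ is a splitting of the same multisets, and its sequence consists of the absolute values of the sequence for $w$.

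Suppose $w\sim D$. The steps strictly inside an arc of $D$ cancel in pairs. So the steps at its ends pass between the same two levels in opposite directions. This remains true after taking absolute values, and so $w'\sim D$. Now apply Theorem~\ref{thm:criterion} to the difference of the indicator functions of $w'$ and $w$.

For~(2), the word of the sorted pair alternates in sign. It is compatible with every cup diagram, since an arc encloses an even number of points. The same application of Theorem~\ref{thm:criterion} finishes the proof.
\end{proof}

\begin{cor}\label{cor:crystal}
For strict partitions $\lambda$ and $\mu$ with at most $n$ parts, there is a strict embedding of $\q(n)$-crystals
\[
\SDT(\lambda)\otimes\SDT(\mu)\lhook\joinrel\longrightarrow\SDT(\lambda\wedge\mu)\otimes\SDT(\lambda\vee\mu).
\]
\end{cor}

\begin{proof}
Both pairs have the same total length, so Corollary~\ref{cor:transfer} also holds for $P$-functions. Thus each $\SDT(\nu)$ occurs at least as often on the right as on the left.
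\end{proof}

\begin{ex}
Let $\lambda=(3)$ and $\mu=(2,1)$, so $\lambda\wedge\mu=(2)$ and $\lambda\vee\mu=(3,1)$. Then
\[
P_3P_{21}=P_{51}+P_{42}+P_{321},\qquad P_2P_{31}=P_{51}+2P_{42}+P_{321}.
\]
The complement of the embedding is one copy of $\SDT(4,2)$.
\end{ex}

\begin{remark}
When $\mathbf b$ is empty and only partitions of even length occur, the sums in Theorem~\ref{thm:criterion} are combinations of products of complementary Pfaffians of the matrix $(Q_{(\kappa_i,\kappa_j)})$. Our hypothesis is then the diagram condition for network positivity in~\cite{LP08}.
\end{remark}

\subsection{Equivariant $K$-theory}

We return to an arbitrary cominuscule variety $X$. Let $\cY_{\lambda,\mu}$ be the closure of $X^\lambda\times X^\mu\times(\Aff^1\setminus0)$ in $\cD$, and let $Y_{\lambda,\mu}$ be its scheme-theoretic fiber at $t=0$. The variety $\cY_{\lambda,\mu}$ is stable under the smooth group scheme $\mathcal B$ over $\Aff^1$ with fibers $B_-(R_t)$.

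\begin{prop}\label{prop:rational}
If $G$ is simply laced, then $\cY_{\lambda,\mu}$ has rational singularities, and $Y_{\lambda,\mu}$ is a closed subscheme of $Y_{\lambda\wedge\mu,\lambda\vee\mu}$.
\end{prop}

\begin{proof}
The group $G\times\CC^\times$ acts on the smooth variety $\cD$, with $\CC^\times$ rescaling $z$ and $t$. The open subset $X\times X\times(\Aff^1\setminus0)$ shows that $\cD$ is spherical and that $\cY_{\lambda,\mu}$ is an orbit closure of $B_-\times\CC^\times$. Birationality of the raising maps can be checked on this open subset. So $\cY_{\lambda,\mu}$ is multiplicity-free by Theorem~\ref{thm:spherical}(\ref{sph:AP}). Types $G_2$, $F_4$, and $E_8$ have no minuscule coweights, so Theorem~\ref{thm:spherical}(\ref{sph:Brion}) gives the first claim.

The Cartier divisor $Y_{\lambda,\mu}$ is therefore Cohen--Macaulay. By Theorem~\ref{thm:cycles}, it is generically reduced, hence reduced, and each of its components lies in $Y_{\lambda\wedge\mu,\lambda\vee\mu}$.
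\end{proof}

\begin{thm}\label{thm:K}
The structure constants in~\eqref{eq:constants} satisfy
\[
k_{\lambda,\mu}^{\nu,J}\le k_{\lambda\wedge\mu,\lambda\vee\mu}^{\nu,J}
\]
in the following cases:
\begin{enumerate}
\item\label{K:minuscule} $X$ is minuscule, and $\nu$ and $J$ are arbitrary;
\item\label{K:cohomology} $X$ is any cominuscule variety, and $|\nu|+|J|=|\lambda|+|\mu|$.
\end{enumerate}
\end{thm}

\begin{proof}
Put $d=|\nu|+|J|-|\lambda|-|\mu|$.

\smallskip\noindent
\emph{Step 1: extracting the coefficient.}
We follow~\cite{AGM}. Let $\PP=\prod_i\PP^{J_i}$, and let $H\subset\PP$ be the sum of the pullbacks of one hyperplane from each factor. Take the principal $T$-bundle over $\PP$ for which the $T$-module of weight $\beta_i$ induces $\cO(1)$ from the $i$-th factor. For a $T$-variety $Z$, write $Z_\PP$ for the associated bundle. Set $F=(X_\nu)_\PP$, and let $\partial\subset F$ be the union of $(\partial X_\nu)_\PP$ and the preimage of $H$.

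The class $-y_i$ induces the class of a hyperplane in the $i$-th factor. Hence $\chi(\PP,y^{J'}\cO(-H))=(-1)^{|J|}\delta_{J,J'}$, and (S1) gives
\begin{equation}\label{eq:chi}
k_{\lambda,\mu}^{\nu,J}=(-1)^d\chi\bigl(X_\PP,\ [\cO_{X^\lambda_\PP}]\,[\cO_{X^\mu_\PP}]\,[\cO_F(-\partial)]\bigr).
\end{equation}
This vanishes for dimension reasons if $d<0$, so assume $d\ge0$.

\smallskip\noindent
\emph{Step 2: a family of intersections.}
Let $\mathfrak n$ be the Lie algebra of $N_+$. The vector bundle $\mathfrak n_\PP$ is globally generated. Let
\[
\Sigma=\Aff^1\times H^0(\PP,\mathfrak n_\PP)\times H^0(\PP,\mathfrak n_\PP).
\]
A point $\gamma=(t,\xi,\xi')\in\Sigma$ defines a map $F\to(\cD_t)_\PP$. It sends a point $x$ over $u\in\PP$, regarded as a constant $R_t$-point, to $\exp\bigl(\xi(u)+z\xi'(u)\bigr)x$. Let $\cW\subset\Sigma\times F$ be the scheme-theoretic preimage of $(\cY_{\lambda,\mu})_\PP$. The projection $\pi\colon\cW\to\Sigma$ is projective. We also write $\partial$ for its preimage in $\cW$.

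Trivialize the $T$-bundle over an open set $U\subset\PP$, and consider
\[
(\mathcal B\times_{\Aff^1}\Sigma)\times U\times X_\nu\longrightarrow\cD\times U\times X_\nu,\qquad
(g,\gamma,u,x)\longmapsto\bigl(g\exp(\xi(u)+z\xi'(u))x,\,u,\,x\bigr).
\]
Both sides are smooth over $\Aff^1\times U\times X_\nu$. On each fiber, the map is composed of the surjective linear evaluation at $u$, the exponential isomorphism, the open immersion $B_-(R_t)\times N_+(R_t)\to G(R_t)$, and an orbit map $G(R_t)\to X(R_t)$. Therefore the map is smooth. The preimage of $\cY_{\lambda,\mu}\times U\times X_\nu$ is $\mathcal B\times_{\Aff^1}\cW|_U$. We conclude that
\begin{equation}\label{eq:local}
(\cW,\partial)\text{ is modeled, locally in the smooth topology, on }(\cY_{\lambda,\mu}\times F,\ \cY_{\lambda,\mu}\times\partial).
\end{equation}

In particular, $\cW$ has pure dimension $\dim\Sigma+d$, and $t$ is not a zero divisor on it. The local ring of $\Sigma$ at the generic point of $\{t=0\}$ is a discrete valuation ring with uniformizer $t$. So $\pi$ is flat over an open set $\Sigma^\circ$ that meets $\{t=0\}$. The fibers $\cW_\gamma$ over $\Sigma^\circ$ have pure dimension $d$ or are empty.

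For $\gamma\in\Sigma^\circ$ with $t\ne0$, the fiber is the intersection of $F$ with translates of $X_\PP^\lambda$ and $X_\PP^\mu$. The translating automorphisms belong to a family parametrized by an affine space and containing the identity, so they act trivially on $K(X_\PP)$. This is a proper intersection of Cohen--Macaulay subschemes of a smooth variety, and hence
\begin{equation}\label{eq:class}
[\cO_{\cW_\gamma}]=[\cO_{X^\lambda_\PP}]\,[\cO_{X^\mu_\PP}]\,[\cO_F].
\end{equation}

\smallskip\noindent
\emph{Step 3: vanishing.}
Suppose $G$ is simply laced. By~\eqref{eq:local}, Proposition~\ref{prop:rational}, and (S2), the scheme $\cW$ has rational singularities. By (S3), $\partial$ is a Cartier divisor. Let $f\colon\widetilde\cW\to\cW$ be a projective resolution such that the reduced preimage $\widetilde\partial$ of $\partial$ has simple normal crossings. The sheaf $f_*\omega_{\widetilde\cW}(\widetilde\partial)$ does not depend on the resolution, and its formation commutes with smooth base change and with products. The same three facts therefore give
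\[
f_*\omega_{\widetilde\cW}(\widetilde\partial)=\omega_\cW(\partial).
\]

Adding a large multiple of the preimage of $H$ to $(\partial X_\nu)_\PP$ gives an ample divisor on $F$. Its pullback $\Theta$ to $\widetilde\cW$ has support $\widetilde\partial$, and it is nef and big relative to both $f$ and $\pi f$. For small rational $\epsilon>0$, the coefficients of $\widetilde\partial-\epsilon\Theta$ lie strictly between $0$ and $1$. By the relative Kawamata--Viehweg theorem, $\omega_{\widetilde\cW}(\widetilde\partial)$ has no higher direct images under $f$ or $\pi f$. Thus
\[
R^j\pi_*\omega_\cW(\partial)=0\qquad(j>0).
\]

Over $\Sigma^\circ$, the map $\pi$ is flat with Cohen--Macaulay fibers. So $\omega_\cW$ is flat over $\Sigma^\circ$ and restricts to the dualizing sheaf of each fiber. Cohomology and base change, by descending induction on $j$, give $H^j(\cW_\gamma,\omega_{\cW_\gamma}(\partial))=0$ for all $j>0$ and all $\gamma\in\Sigma^\circ$. By Serre duality, the line bundle $\cO(-\partial)$ on $\cW_\gamma$ has cohomology only in degree $d$. Its Euler characteristic is constant on $\Sigma^\circ$, so~\eqref{eq:chi} and~\eqref{eq:class} yield
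\begin{equation}\label{eq:top}
k_{\lambda,\mu}^{\nu,J}=\dim H^d\bigl(\cW_\gamma,\cO(-\partial)\bigr)\qquad\text{for every }\gamma\in\Sigma^\circ.
\end{equation}

\smallskip\noindent
\emph{Step 4: comparison.}
Let $\cW'$ be the family constructed from $(\lambda\wedge\mu,\lambda\vee\mu)$. Take a general $\gamma\in\Sigma$ with $t=0$, so that both families are flat near $\gamma$.

In case~(\ref{K:minuscule}), Proposition~\ref{prop:rational} shows that $\cW_\gamma$ is a closed subscheme of $\cW'_\gamma$. Since $\dim\cW'_\gamma\le d$, the restriction map
\[
H^d\bigl(\cW'_\gamma,\cO(-\partial)\bigr)\longrightarrow H^d\bigl(\cW_\gamma,\cO(-\partial)\bigr)
\]
is surjective. The inequality follows from~\eqref{eq:top}.

In case~(\ref{K:cohomology}) we have $d=0$, and Step~3 is not needed. The boundary $\partial$ does not contribute to~\eqref{eq:chi} for dimension reasons. By~\eqref{eq:class} and flatness, the two constants are the lengths of $\cW_\gamma$ and $\cW'_\gamma$. By Theorem~\ref{thm:cycles}, the nonreduced locus of $Y_{\lambda,\mu}$ has positive codimension, and its complement is a subscheme of $Y_{\lambda\wedge\mu,\lambda\vee\mu}$. This locus is $B_-(R_0)$-stable, so the smooth map of Step~2 shows that its preimage in $\cW$ has dimension less than $\dim\Sigma-1$. The preimage therefore misses the fiber over $\gamma$, and again $\cW_\gamma\subseteq\cW'_\gamma$.
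\end{proof}

The case $J=0$ for Grassmannians is the conjecture of~\cite{TY}. Let $G_\lambda$ be the symmetric Grothendieck functions and $GP_\lambda$ the $K$-theoretic Schur $P$-functions, with parameter $\beta$. Their structure constants are $\beta^{|\nu|-|\lambda|-|\mu|}k_{\lambda,\mu}^{\nu,0}$ for sufficiently large Grassmannians~\cite{Buch} and maximal orthogonal Grassmannians~\cite{IN}, respectively. Both are minuscule, so we obtain the following.

\begin{cor}
For partitions $\lambda$ and $\mu$, the difference $G_{\lambda\wedge\mu}G_{\lambda\vee\mu}-G_\lambda G_\mu$ is a $\ZZ_{\ge0}[\beta]$-linear combination of the $G_\nu$. For strict partitions, the same holds with $GP$ in place of $G$.
\end{cor}

Two questions remain open. First, our argument does not give the full $K$-theoretic inequality for Lagrangian Grassmannians. These are the only cominuscule varieties left, since the ideals for an odd quadric form a chain. There the varieties $X^\lambda\times X^\mu$ need not be multiplicity-free, and we do not know whether $\cY_{\lambda,\mu}$ has rational singularities. Second, the embedding in Corollary~\ref{cor:crystal} is obtained by comparing multiplicities. We do not have a description of it on decomposition tableaux like the one given in~\cite{SS} for embeddings between single crystals.

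\end{document}
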